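# Braided Wick algebras are Cuntz–Toeplitz algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Jørgensen–Schmitt–Werner conjecture: if $T$ is a self-adjoint solution of the braid equation on $\mathbb C^d\otimes\mathbb C^d$ with $\|T\|<1$, then the universal C\*-algebra of the associated Wick relations is the Cuntz–Toeplitz algebra. We also show that its Fock representation is faithful. Both statements were open even for the $q$-commutation relations. The proofs allow coefficients in a C\*-algebra.

## 1. Introduction

Let $T$ be a self-adjoint operator on $\mathbb C^d\otimes\mathbb C^d$ with $\|T\|<1$. Let $\mathcal W(T)$ be the universal unital C\*-algebra generated by $a_1,\dots,a_d$ subject to

$$a_i^*a_j=\delta_{ij}1+\sum_{k,l}\langle e_i\otimes e_k,\,T(e_j\otimes e_l)\rangle\,a_ka_l^*.\tag{1}$$

Inner products are linear in the second variable. The algebra $\mathcal W(0)$ is the Cuntz–Toeplitz algebra $\mathcal E_d$. We call $T$ *braided* if $T_1T_2T_1=T_2T_1T_2$, where $T_1=T\otimes1$ and $T_2=1\otimes T$.

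The basic example is $T(e_j\otimes e_i)=q_{ij}\,e_i\otimes e_j$ for a Hermitian matrix $Q=(q_{ij})$. It gives

$$a_i^*a_j=\delta_{ij}1+q_{ij}\,a_ja_i^*.\tag{2}$$

When $q_{ij}\equiv q$, these are the $q$-canonical commutation relations ($q$-CCR).

The following conjecture originates with Jørgensen, Schmitt and Werner [JSW1, JSW2]. It is stated in this form as Conjecture 1.1 of [KOPWY] and of [Ku].

**Conjecture.** If $T$ is self-adjoint and braided and $\|T\|<1$, then $\mathcal W(T)\cong\mathcal E_d$.

### Previous results

- Jørgensen, Schmitt and Werner proved the isomorphism for $\|T\|<\sqrt2-1$, with refinements for semidefinite $T$.
- For the $q$-CCR, Dykema and Nica [DN] identified the *image of the Fock representation* with $\mathcal E_d$ for $|q|<0.44$. Kennedy and Nica [KN] proved that this image is exact for all $|q|<1$. Kuzmin [Ku] identified it with $\mathcal E_d$ for all $|q|<1$, using classification theory. He left faithfulness of the Fock representation open.
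- For (2) with $q_{ii}=0$, Kuzmin and Pochekai [KuP] proved nuclearity and faithfulness of the Fock representation. In this family the isomorphism was also known for $d=2$ [JPS], and for two Cuntz–Toeplitz families coupled by one parameter [KOPWY].

### New results

**Theorem A.** *Let $T$ be self-adjoint and braided, with $\|T\|<1$.*

1. *The Fock representation $\lambda$ of $\mathcal W(T)$ is faithful.*
2. *There is a degree-preserving unitary $U$ from the full Fock space onto the $T$-deformed Fock space, fixing the vacuum, such that $U\mathcal E_dU^*=\lambda(\mathcal W(T))$.*

*Hence $\mathcal W(T)\cong\mathcal E_d$. The isomorphism is equivariant for the group $\{u\in U(d):[u\otimes u,T]=0\}$.*

We prove this for C\*-correspondences in Theorems 2 and 7. That generality also gives a nuclearity criterion (Corollary 8) and part (c) of the next result.

**Corollary B.** *Let $\mathcal W(Q)$ be the universal C\*-algebra of (2).*

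*(a) With $d$ generators and all $|q_{ij}|<1$, we have $\mathcal W(Q)\cong\mathcal E_d$.*

*(b) With countably infinitely many generators and all $|q_{ij}|<1$, we have $\mathcal W(Q)\cong\mathcal O_\infty$.*

*(c) Suppose that $\{1,\dots,d\}$ is partitioned into blocks, with $|q_{ij}|<1$ within each block and $|q_{ij}|=1$ between different blocks. Then $\mathcal W(Q)\cong\mathcal W(Q^0)$, where $Q^0$ is obtained by replacing the entries within blocks by $0$.*

### Method

The proof of faithfulness resembles the scheme that Kakariadis [Ka], building on Katsura [Kat], used for nuclearity of Nica–Pimsner algebras, and borrows its tail ideals and lowest-degree argument. One passes to the gauge-fixed algebra and cuts it into a finite box of degrees and a tail ideal. The box is handled by a lowest-degree argument in the Fock module. The tail is studied through the embedding of its lowest layer.

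For Wick relations the boxes are no longer subalgebras, and the lowest layer no longer embeds multiplicatively. We show that the tails are still ideals, and that the action on the $n$-th tail is modelled on the $n$-th Fock layer up to an exponentially small error.

For the isomorphism we use parallel transport of the Fock inner products along the path $tT$, and prove that the transport is quasi-local. This idea comes from quasi-adiabatic continuation and Lieb–Robinson bounds for spin chains [HW, BMNS, LR]. It applies here because of a uniform factorization of the deformed Fock space (Proposition 4).

## 2. The setting

Let $A$ be a unital C\*-algebra and $X$ a C\*-correspondence over $A$ with unital left action. For Theorem A, take $A=\mathbb C$ and $X=\mathbb C^d$.

Put $X_n=X^{\otimes n}$ and $X_0=A$, and let $1_n$ be the identity of $X_n$. A *bimodule map* is an adjointable operator commuting with the left action. For $\xi\in X$ write
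$$L_\xi\zeta=\xi\otimes\zeta,\qquad L_\xi^\dagger(\eta\otimes\zeta)=\langle\xi,\eta\rangle\zeta.$$

Fix $0<q<1$ and a self-adjoint braided bimodule map $T$ on $X_2$ with $\|T\|\le q$. We assume that $L_\xi^\dagger TL_\eta\in\mathcal K(X)$ for all $\xi,\eta\in X$. This is automatic when $X$ is finitely generated projective. The symbol $\lesssim$ denotes an inequality up to a constant depending only on $q$.

### The universal algebra

A *representation* of $(X,T)$ is a unital representation $\pi$ of $A$ on a Hilbert space $K$, together with a bounded left $A$-linear map $a:X\otimes_\pi K\to K$ such that

$$a^*a=1+(1\otimes a)(T\otimes1)(1\otimes a^*).\tag{3}$$

Then $\|a\|^2\le1+q\|a\|^2$, so $\|a\|^2\le(1-q)^{-1}$. With $a(\xi)=aL_\xi$, equation (3) is equivalent to

$$a(\xi)^*a(\eta)=\pi(\langle\xi,\eta\rangle)+a(L_\xi^\dagger TL_\eta\otimes1)a^*.\tag{4}$$

For a rank-one operator we have $a(\theta_{\zeta,\zeta'}\otimes1)a^*=a(\zeta)a(\zeta')^*$. So the last term of (4) is a norm limit of sums of such products, and in the scalar case (4) is (1).

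Let $\mathcal W=\mathcal W(X,T)$ be the universal C\*-algebra generated by the elements $\pi(b)$ and $a(\xi)$. The bound on $\|a\|$ is equivalent to the matrix inequalities
$$[a(\xi_i)^*a(\xi_j)]\le(1-q)^{-1}[\pi(\langle\xi_i,\xi_j\rangle)].$$
These inequalities and (4) are preserved by \*-homomorphisms. Hence every unital representation of $\mathcal W$ comes from a pair $(\pi,a)$.

The gauge action of $\mathbb T$ fixes $\pi(b)$ and sends $a(\xi)$ to $za(\xi)$. The algebra $\mathcal W(X,0)$ is the Toeplitz–Pimsner algebra $\mathcal T_X$.

### The Fock module

Write $y^\dagger$ and $\|y\|_0$ for the usual adjoint and norm of an operator on $X_n$. Let $T_i$ be $T$ acting in positions $i,i+1$. For $w\in S_n$, let $T_w$ be the product of the $T_i$ along a reduced expression for $w$. It is well defined by the braid relations. Set

$$P_n=\sum_{w\in S_n}T_w,\qquad C_k=T_1\cdots T_k,\qquad P_0=C_0=1,$$
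$$R_n=1+T_1+T_1T_2+\dots+T_1\cdots T_{n-1},$$
$$R_n'=1+T_{n-1}+T_{n-1}T_{n-2}+\dots+T_{n-1}\cdots T_1.$$

We regard $C_k$ as an operator on $X_{k+1}$. We have $P_n^\dagger=P_n$, and decomposition into cosets gives

$$P_n=(1\otimes P_{n-1})R_n=(P_{n-1}\otimes1)R_n'.\tag{5}$$

The braid relations give $C_nT_i=T_{i+1}C_n$ for $i<n$. Therefore

$$C_n(P_n\otimes1)=(1\otimes P_n)C_n.\tag{6}$$

For Hilbert spaces the next lemma is due to Bożejko and Speicher [BS] and Bożejko [Bo], following Zagier [Z]. Put $\kappa=\prod_{k\ge1}\frac{1+q^k}{1-q^k}$.

**Lemma 1.** *The operator $P_n$ is positive and invertible. The spectra of $R_n$ and $R_n'$ lie in $[\kappa^{-1},\kappa]$. If $\Pi$ is $1\otimes P_{n-1}$ or $P_{n-1}\otimes1$, then $\kappa^{-1}\Pi\le P_n\le\kappa\Pi$.*

*Proof.* On $X_{n+1}$ we have $T_1C_n(T_1\cdots T_k)=(T_1\cdots T_{k+1})C_n$ for $0\le k<n$. Summing over $k$ gives $T_1C_n(R_n\otimes1)=(R_{n+1}-1)C_n$. Since $R_{n+1}=R_n\otimes1+C_n$, we obtain
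$$R_{n+1}(1-C_n)=(1-T_1C_n)(R_n\otimes1).$$
By induction, $R_n$ is invertible and
$$\|R_n^{-1}\|_0\le\prod_{k=1}^{n-1}\frac{1+q^k}{1-q^{k+1}}\le\kappa.$$
Also $\|R_n\|_0\le(1-q)^{-1}\le\kappa$. Replacing $T_i$ by $T_{n-i}$ gives the same bounds for $R_n'$.

By (5), $P_n$ is invertible. This holds for $tT$ for every $t\in[0,1]$, and $P_n=1$ at $t=0$. So $P_n$ is positive by continuity. Finally, the positive operator $\Pi^{-1/2}P_n\Pi^{-1/2}$ is similar to $R_n$ or to $R_n'$, which gives the remaining claims. ∎

Let $F_n$ be the correspondence $X_n$ with inner product $\langle\xi,P_n\eta\rangle$. From now on, for $y\in\mathcal L(X_n)$, the symbols $\|y\|$ and $y^*=P_n^{-1}y^\dagger P_n$ refer to $F_n$ unless other spaces are specified. We record two facts.

**(F1)** The identity maps between $F_n$ and either $X\otimes F_{n-1}$ or $F_{n-1}\otimes X$ have norm at most $\kappa^{1/2}$ in both directions. The adjoints of the two maps into $F_n$ are $R_n$ and $R_n'$, respectively.

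**(F2)** The map $C_n:F_n\otimes X\to X\otimes F_n$, and the map $C_n^\dagger$ in the opposite direction, have norm at most $q^n$.

The first follows from Lemma 1 and (5). The second follows because (6) also holds with $P_n^{1/2}$ in place of $P_n$.

Let $F=\bigoplus_{n\ge0}F_n$, and let $\ell:X\otimes F\to F$ be the direct sum of the identity maps $X\otimes F_{n-1}\to F_n$. Thus
$$\ell(\xi)\zeta=\xi\otimes\zeta,\qquad \ell(\xi)^*|_{F_n}=L_\xi^\dagger R_n\quad(n\ge1).$$
The identity $R_{n+1}=1+T_1(1\otimes R_n)$ says that $\ell$ satisfies (3). We obtain the gauge-equivariant *Fock representation* $\lambda:\mathcal W\to\mathcal L(F)$. In particular $A$ embeds in $\mathcal W$.

## 3. Faithfulness: boxes and tails

**Theorem 2.** *The Fock representation of $\mathcal W(X,T)$ is faithful.*

Represent $\mathcal W$ faithfully on $K$ through a pair $(\pi,a)$. Let $B$ be the gauge-fixed algebra. For $x\in B$ put $\lambda_n(x)=\lambda(x)|_{F_n}$.

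A *balanced polynomial* is a linear combination of words in the $\pi(b)$, $a(\xi)$ and $a(\xi)^*$, each having equally many factors of the last two kinds. Balanced polynomials form a dense \*-subalgebra of $B$.

Define bounded $A$-linear maps $M_n:F_n\otimes K\to K$ by
$$M_0(b\otimes h)=\pi(b)h,\qquad M_n=a(1\otimes M_{n-1}).$$
For $\xi\in X_n$ write $a(\xi)h=M_n(\xi\otimes h)$.

**Lemma 3.** *Let $x$ be a balanced polynomial. There is a constant $c_x$ such that, for all large $n$, some bounded operator $Y_n$ on $F_n\otimes K$ satisfies*
$$xM_n=M_nY_n,\qquad \|Y_n-\lambda_n(x)\otimes1\|\le c_xq^n.$$

*Proof.* We first show that, for $n\ge1$,

$$a^*M_n=(1\otimes M_{n-1})(R_n\otimes1)+(1\otimes M_n)(C_n\otimes1)(1_n\otimes a^*).\tag{7}$$

For $n=1$ this is (3). For the inductive step, (3) gives
$$a^*M_{n+1}=1\otimes M_n+(1\otimes a)T_1(1\otimes a^*M_n).$$
Substitute (7) and move $T_1$ past $1_2\otimes M_{n-1}$ and $1_2\otimes M_n$. The identities $1+T_1(1\otimes R_n)=R_{n+1}$ and $T_1(1\otimes C_n)=C_{n+1}$ then give (7) for $n+1$.

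Since $M_n=M_{n-1}(1_{n-1}\otimes a)$, the last term of (7) equals $(1\otimes M_{n-1})E_n$, where $E_n$ is the composite

$$\begin{aligned}F_n\otimes K&\xrightarrow{1\otimes a^*}F_n\otimes X\otimes K\xrightarrow{C_n\otimes1}X\otimes F_n\otimes K\\&\xrightarrow{\ \mathrm{id}\ }X\otimes F_{n-1}\otimes X\otimes K\xrightarrow{1\otimes a}X\otimes F_{n-1}\otimes K.\end{aligned}$$

By (F1) and (F2), $\|E_n\|\le\kappa^{1/2}(1-q)^{-1}q^n$. We therefore have

$$\begin{aligned}\pi(b)M_n&=M_n(b\otimes1),\\ a(\xi)M_n&=M_{n+1}(\ell(\xi)\otimes1),\\ a(\xi)^*M_n&=M_{n-1}\big(\ell(\xi)^*\otimes1+L_\xi^\dagger E_n\big).\end{aligned}$$

Apply these identities successively to the letters of a word, with $n$ larger than its length. The factors that appear to the right of $M$ are bounded uniformly in $n$. Each differs from the corresponding Fock operator by $O(q^n)$. The lemma follows by linearity. ∎

*Proof of Theorem 2.* By (4) and induction on $k$, the closed span of the monomials $a(\xi)a(\eta)^*$, with $\xi\in X_k$, $\eta\in X_l$ and $k,l\ge0$, is invariant under left multiplication by the generators and their adjoints. It therefore equals $\mathcal W$. Define the tails
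$$J_n=\overline{\operatorname{span}}\{a(\xi)a(\eta)^*:\xi,\eta\in X_k,\ k\ge n\}.$$
Averaging over the gauge action gives $B=J_0$.

*The box.* We claim that

$$J_n=\bigcap_{k<n}\ker\lambda_k.\tag{8}$$

The inclusion $\subseteq$ is clear. For the converse, consider the bounded linear map $\psi_k(y)=M_k(y\otimes1)M_k^*$ on $\mathcal L(F_k)$.

If $x=a(\xi)a(\eta)^*$ with $\xi,\eta\in X_k$, then $\lambda_k(x)$ is the rank-one operator $\theta_{\xi,\eta}$ of $F_k$, so $\psi_k(\lambda_k(x))=x$. Monomials of higher degree lie in $J_{k+1}$ and are killed by $\lambda_k$. By continuity,
$$x-\psi_k(\lambda_k(x))\in J_{k+1}\qquad(x\in J_k).$$
Thus $J_k\cap\ker\lambda_k\subseteq J_{k+1}$, and (8) follows by induction. In particular $J_n$ is an ideal of $B$, and
$$\|x+J_n\|=\max_{k<n}\|\lambda_k(x)\|\qquad(x\in B).$$

*The tail.* Let $x$ be a self-adjoint balanced polynomial, and take $Y_n$ from Lemma 3. If $h=M_n\zeta$, then
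$$\|x^jh\|=\|M_nY_n^j\zeta\|\le\|M_n\|\,\|\zeta\|\,\|Y_n\|^j\qquad(j\ge1).$$
Hence the spectral measure of $x$ at $h$ is supported in $[-\|Y_n\|,\|Y_n\|]$. This is the classical argument for symmetrizable operators [La]. It gives $\|xh\|\le\|Y_n\|\,\|h\|$ for all $h\in\overline{\operatorname{ran}M_n}$.

*Combining the two.* The subspace $\overline{J_nK}$ reduces $B$ and is contained in $\overline{\operatorname{ran}M_n}$. On its orthogonal complement, $B$ acts through $B/J_n$. Therefore

$$\|x\|\le\max_{k\le n}\|\lambda_k(x)\|+c_xq^n.$$

Letting $n\to\infty$ gives $\|x\|\le\|\lambda(x)\|$. Applying this to $x=y^*y$ for balanced polynomials $y$ shows that $\lambda$ is isometric on $B$. Since $\lambda$ is gauge-equivariant and the conditional expectation onto $B$ is faithful, $\lambda$ is injective. ∎

## 4. Uniform factorization of the Fock module

Iterating Lemma 1 compares $P_{k+m}$ with $P_k\otimes P_m$ only up to exponentially growing constants. We need constants independent of $k$ and $m$. The upper bound below is standard; the points to be proved are the lower bound and part (ii).

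**Proposition 4.** *(i) There is a constant $c$, depending only on $q$, such that*
$$c^{-1}P_k\otimes P_m\le P_{k+m}\le c\,P_k\otimes P_m\qquad(k,m\ge0).$$
*Consequently $\|1_i\otimes y\otimes1_j\|\le c^2\|y\|$ for every bimodule map $y$ on $X_k$.*

*(ii) For every such $y$, with $k\ge1$, and every $m\ge0$,*
$$\|(y\otimes1_{m+1})^*-(y\otimes1_m)^*\otimes1\|\lesssim q^m\|y\|.$$

*Proof.* (i) Fix $k\ge1$ and put $D_m=(P_k\otimes P_m)^{-1}P_{k+m}$. This is a positive invertible operator on $F_k\otimes F_m$. We must bound the spectral radii $r(D_m^{\pm1})$ uniformly in $k$ and $m$. Comparing both $P_{k+m}$ and $P_k\otimes P_m$ with $P_k\otimes1_m$ by Lemma 1 gives

$$r(D_m^{\pm1})\le\kappa^{2m}.\tag{9}$$

Write $R'_{k+m+1}=S+Z$, where
$$S=1_k\otimes R'_{m+1},\qquad Z=T_{k+m}\cdots T_k\,(R_k'\otimes1_{m+1}).$$
By (5),

$$SD_{m+1}=(D_m\otimes1)(S+Z).\tag{10}$$

We estimate these operators on $E=F_k\otimes F_m\otimes X$. There $S$ is positive by (F1), so $\|S^{\pm1}\|_E\le\kappa$. The operator $Z$ is the composite
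$$E\xrightarrow{R_k'\otimes\mathrm{id}}F_{k-1}\otimes X\otimes F_{m+1}\xrightarrow{1\otimes C_{m+1}^\dagger}F_{k-1}\otimes F_{m+1}\otimes X\xrightarrow{\ \mathrm{id}\ }E.$$
The three maps have norms at most $\kappa$, $q^{m+1}$ and $\kappa$. For the last one, pass through $F_{k-1}\otimes X\otimes F_m\otimes X$. Hence
$$\|Z\|_E\le\kappa^2q^{m+1},\qquad\|ZS^{-1}\|_E\le\delta_m:=\kappa^3q^{m+1}.$$

By (10), $D_{m+1}$ is similar to $(D_m\otimes1)(1+ZS^{-1})$. Positivity of $D_m$ gives $\|D_m^{\pm1}\otimes1\|_E\le r(D_m^{\pm1})$. So whenever $\delta_m\le\frac12$,
$$r(D_{m+1}^{\pm1})\le(1+2\delta_m)\,r(D_m^{\pm1}).$$
The sequence $(\delta_m)$ is summable and independent of $k$. Using (9) for the finitely many initial values of $m$, we obtain the required bound.

The consequence follows by comparing $P_{i+k+j}$ with $P_i\otimes P_k\otimes P_j$.

(ii) By (i), the norms of $E$, $F_k\otimes F_{m+1}$ and $F_{k+m+1}$ are uniformly equivalent. By (10), the operator
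$$D_{m+1}-S^{-1}(D_m\otimes1)S=S^{-1}(D_m\otimes1)Z$$
has norm $\lesssim q^m$.

The inner product of $F_k\otimes F_{m+1}$ is $\langle\cdot,S\,\cdot\rangle_E$. On that module, $D_{m+1}$ is self-adjoint, and $S^{-1}(D_m\otimes1)S$ is the adjoint of $D_m\otimes1$. Taking adjoints there gives
$$\|D_{m+1}-D_m\otimes1\|\lesssim q^m.$$
Since $\|D_m^{\pm1}\|\lesssim1$, the same estimate holds for the inverses. The claim now follows from the formula
$$(y\otimes1_m)^*=D_m^{-1}(y^*\otimes1_m)D_m.\qquad∎$$

## 5. The isomorphism

For $t\in[0,1]$ the operator $tT$ satisfies our hypotheses with the same $q$. Write $P_n(t)$, $R_n(t)$, $F_n(t)$, $\ell_t$ and $\|\cdot\|_t$ for the corresponding objects. All earlier estimates are uniform in $t$.

We keep $C_k=T_1\cdots T_k$, without factors of $t$. Equation (6) holds with $P_k(t)$ in place of $P_k$, so the arguments for (F1) and (F2) give $\|C_k\|_t\le\kappa q^k$.

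Let a dot denote $d/dt$, and define bimodule maps
$$G_n(t)=-\tfrac12P_n(t)^{-1}\dot P_n(t),\qquad g_n=G_n-1\otimes G_{n-1}\quad(n\ge1).$$
Fix numbers $q<\rho<\beta<1$ depending only on $q$.

**Lemma 5.** *For $n\ge1$ and $m\ge0$, we have $\|g_{n+m}(t)-g_n(t)\otimes1_m\|_t\lesssim\rho^n$.*

*Proof.* We suppress $t$. Differentiating $P_n=R_n^\dagger(1\otimes P_{n-1})$ and using (5) gives

$$g_n=-\tfrac12P_n^{-1}\dot R_n^\dagger(1\otimes P_{n-1})=-\tfrac12(\dot R_n)^*R_n^{-1}.\tag{11}$$

On $F_n$ the operator $R_n$ equals $\ell\ell^*$, so it is positive and $\|R_n^{-1}\|\le\kappa$. Since $R_{n+1}-R_n\otimes1=t^nC_n$, Proposition 4(i) gives
$$\|R_{n+1}^{-1}-R_n^{-1}\otimes1\|\lesssim q^n.$$

Next,
$$\dot R_n=\sum_{k=1}^{n-1}kt^{k-1}\,C_k\otimes1_{n-k-1},$$
so $\|\dot R_n\|\lesssim1$. Applying Proposition 4(ii) to each $C_k$ gives
$$\|(\dot R_{n+1})^*-(\dot R_n)^*\otimes1\|\lesssim nq^n+\sum_{k=1}^{n-1}kq^kq^{n-k-1}\lesssim n^2q^n.$$

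By (11), $\|g_{n+1}-g_n\otimes1\|\lesssim n^2q^n$. Telescoping, with Proposition 4(i), proves the lemma. ∎

For $s,t\in[0,1]$ let $U_n=U_n(t,s)$ solve the linear equation
$$\dot U_n=G_nU_n,\qquad U_n(s,s)=1.$$
It is an invertible element of $C^*(1,T_1,\dots,T_{n-1})\subseteq\mathcal L(X_n)$, with inverse $U_n(s,t)$. Moreover
$$\frac{d}{dt}\big(U_n^\dagger P_nU_n\big)=U_n^\dagger\big(G_n^\dagger P_n+\dot P_n+P_nG_n\big)U_n=0.$$
So $U_n(t,s):F_n(s)\to F_n(t)$ is a unitary bimodule map.

Fix $s$ and put
$$v_n(t)=U_n(t,s)\,\big(1\otimes U_{n-1}(t,s)\big)^{-1}\qquad(n\ge1).$$
By (F1), $\|v_n(t)\|_t\le\kappa$.

**Lemma 6.** *For $1\le n\le N$, we have $\|v_N(t)-v_n(t)\otimes1_{N-n}\|_t\lesssim\beta^n$.*

*Proof.* Fix $N$ and denote the left side by $\varepsilon_n(t)$. Given $n$, put $m=N-n$ and
$$V=U_n\otimes U_m,\qquad V'=1\otimes U_{n-1}\otimes U_m.$$
By Proposition 4(i), the maps $V,V':F_N(s)\to F_N(t)$ and their inverses have norm $\lesssim1$. Since $VV'^{-1}=v_n\otimes1_m$, it follows that

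$$\varepsilon_n(t)\lesssim\|V^{-1}v_NV'-1\|_s.\tag{12}$$

For $0\le i<n$ set
$$h_i=1_i\otimes(g_{N-i}-g_{n-i}\otimes1_m).$$
Lemma 5 and Proposition 4(i) give $\|h_i\|_t\lesssim\rho^{n-i}$. From $G_k=\sum_{i=0}^{k-1}1_i\otimes g_{k-i}$ we get
$$G_N-G_n\otimes1_m-1_n\otimes G_m=\sum_{i=0}^{n-1}h_i,$$
$$1\otimes\big(G_{N-1}-G_{n-1}\otimes1_m-1_{n-1}\otimes G_m\big)=\sum_{i=1}^{n-1}h_i.$$
Since $\dot v_N=G_Nv_N-v_N(1\otimes G_{N-1})$, these identities yield

$$\frac{d}{dt}\big(V^{-1}v_NV'\big)=V^{-1}\Big(h_0v_N+\sum_{i=1}^{n-1}[h_i,v_N]\Big)V'.\tag{13}$$

The operator $h_i$ acts trivially on the first $i$ tensor factors, so it commutes with $v_i\otimes1_{N-i}$. Hence
$$\|[h_i,v_N]\|_t\le2\|h_i\|_t\,\varepsilon_i(t).$$
At $t=s$ we have $V^{-1}v_NV'=1$. Integrating (13) in the fixed norm $\|\cdot\|_s$ and using (12), we obtain
$$\varepsilon_n(t)\lesssim\left|\int_s^t\Big(\rho^n+\sum_{i=1}^{n-1}\rho^{n-i}\varepsilon_i(\tau)\Big)d\tau\right|.$$

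The function $f=\max_{1\le n\le N}\beta^{-n}\varepsilon_n$ is continuous. Since $\rho<\beta$, it satisfies
$$f(t)\lesssim\left|\int_s^t(1+f(\tau))\,d\tau\right|,$$
with a constant independent of $N$. Grönwall's inequality gives $f\lesssim1$. ∎

**Theorem 7.** *Suppose that $X$ is finitely generated projective. Let $\mathcal A_t\subseteq\mathcal L(F(t))$ be the Fock image of $\mathcal W(X,tT)$, and let $U(t,s)=\bigoplus_nU_n(t,s)$. Then*
$$U(t,s)\,\mathcal A_s\,U(t,s)^{-1}=\mathcal A_t.$$
*Consequently $\mathcal W(X,T)\cong\mathcal T_X$, by a gauge-equivariant isomorphism that is the identity on $A$.*

*Proof.* For $k\ge1$ and $y\in\mathcal L(X_k)$, let $\iota_k(y)$ act as $y\otimes1_{N-k}$ on $F_N(t)$ when $N\ge k$, and as $0$ when $N<k$. We first show that $\iota_k(y)\in\mathcal A_t$; compare [Ku, Section 4].

Choose a finite frame $(e_i)$ of $X$, so that $\sum_i\theta_{e_i,e_i}=1$. The positive element
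$$\Lambda=\sum_i\ell_t(e_i)\ell_t(e_i)^*\in\mathcal A_t$$
vanishes on $F_0(t)$ and equals $R_N(t)$ on $F_N(t)$ for $N\ge1$. Its spectrum lies in $\{0\}\cup[\kappa^{-1},\kappa]$, so its generalized inverse $\Lambda^+$ belongs to $\mathcal A_t$.

The element $b(\eta)=\ell_t(\eta)^*\Lambda^+$ acts as $L_\eta^\dagger$ in positive degrees and vanishes in degree zero. If $y$ is the rank-one operator of $X_k$ defined by $\xi_1\otimes\dots\otimes\xi_k$ and $\eta_1\otimes\dots\otimes\eta_k$, then
$$\iota_k(y)=\ell_t(\xi_1)\cdots\ell_t(\xi_k)\,b(\eta_k)\cdots b(\eta_1).$$
Such operators span $\mathcal L(X_k)$, which proves the claim.

Now let $v=0\oplus\bigoplus_{N\ge1}v_N(t)$. With the convention $v_0=0$, the element
$$\sum_{k=1}^n\iota_k(v_k-v_{k-1}\otimes1)\in\mathcal A_t$$
acts as $v_N$ in degrees $N\le n$ and as $v_n\otimes1_{N-n}$ in degrees $N\ge n$. By Lemma 6 these elements converge to $v$ in norm. Hence $v\in\mathcal A_t$.

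By the definition of $v_N$,
$$U(t,s)\,\ell_s(\xi)\,U(t,s)^{-1}=v\,\ell_t(\xi)\in\mathcal A_t.$$
The unitary $U(t,s)$ also intertwines the left actions of $A$. So it conjugates $\mathcal A_s$ into $\mathcal A_t$. Exchanging $s$ and $t$ gives equality.

Finally, take $s=0$ and $t=1$, and apply Theorem 2 to $0$ and to $T$. ∎

*Proof of Theorem A.* Apply Theorems 2 and 7 with $A=\mathbb C$, $X=\mathbb C^d$ and $U=U(1,0)$. We have $U_0=1$, so $U$ fixes the vacuum. If $u\otimes u$ commutes with $T$, then $u^{\otimes n}$ commutes with every $T_i$, and hence with $P_n$ and $U_n$. This gives equivariance. ∎

## 6. Consequences

For $T=0$ and gauge-equivariant quotients, the following is the rank-one case of Kakariadis's criterion [Ka]. See [KaP] for an extension of that criterion to more general product systems.

**Corollary 8.** *Let $(X,T)$ be as in Section 2, with $X$ not necessarily finitely generated. Then $\mathcal W(X,T)$ is exact if and only if $A$ is exact. A quotient $\mathcal Q$ of $\mathcal W(X,T)$ in which $A$ embeds is nuclear if and only if the embedding $A\to\mathcal Q$ is nuclear.*

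*Proof.* Unmarked tensor products of C\*-algebras are minimal. Let $D$ be a unital C\*-algebra. We first prove:

(∗) *If a pair of commuting unital representations of $\mathcal W$ and $D$ on $K$ is min-continuous on $A\odot D$, then it is min-continuous on $\mathcal W\odot D$.*

Let $X\boxtimes D$ be the exterior tensor product, a correspondence over $A\otimes D$. There is a canonical identification
$$(X\boxtimes D)\otimes_{A\otimes D}K=X\otimes_AK.$$
So the given map $a$ is also a representation of $(X\boxtimes D,T\otimes1)$. The Fock module of this pair is $F\boxtimes D$, and its Fock algebra is $\lambda(\mathcal W)\otimes D$. Theorem 2 now gives (∗).

Suppose that $A$ is exact, and let $I$ be a proper ideal of $D$. Apply (∗) to the commuting images of $\mathcal W$ and $D/I$ in $(\mathcal W\otimes D)/(\mathcal W\otimes I)$. Exactness of $A$ supplies the hypothesis. Thus this quotient is $\mathcal W\otimes(D/I)$, and $\mathcal W$ is exact. The converse holds because $A\subseteq\mathcal W$.

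Now let $\mathcal Q=\mathcal W/J$, and suppose that the embedding $A\to\mathcal Q$ is nuclear. Then $A$ is exact, and $A\odot D\to\mathcal Q\otimes_{\max}D$ is min-continuous [BO, Section 3.8]. By (∗), we obtain a homomorphism $\mathcal W\otimes D\to\mathcal Q\otimes_{\max}D$, which vanishes on $J\otimes D$.

Since $\mathcal W$ is exact, it is locally reflexive, and therefore $(\mathcal W\otimes D)/(J\otimes D)=\mathcal Q\otimes D$ [BO, Chapter 9]. Hence $\mathcal Q\otimes D=\mathcal Q\otimes_{\max}D$ for all $D$, so $\mathcal Q$ is nuclear. The converse is immediate. ∎

*Proof of Corollary B.* Part (a) is Theorem A, since $\|T\|=\max|q_{ij}|$.

(b) We use the following facts from [Cu1, Cu2]. For $d\ge2$, the only nontrivial ideal of $\mathcal E_d$ is the ideal $\mathcal K_d$ of compact operators on Fock space. The quotient $\mathcal O_d$ is simple and purely infinite. The invariant $(K_0,[1],K_1)$ equals $(\mathbb Z,1,0)$ for both $\mathcal E_d$ and $\mathcal O_\infty$.

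By universality, $\mathcal W(Q)=\varinjlim\mathcal W_d$, where $\mathcal W_d\cong\mathcal E_d$ is the universal algebra of the first $d$ generators. The vacuum projection $p_d\in\mathcal W_d$ is the spectral projection of $\sum_{i\le d}a_ia_i^*$ at the isolated point $0$. In the Fock representation of $\mathcal W_{d+1}$, its rank in degree $n\ge1$ is
$$(d+1)^n-d(d+1)^{n-1}>0.$$
So its image is not compact. Hence the composite $\mathcal W_d\to\mathcal W_{d+1}\to\mathcal O_{d+1}$ is injective for $d\ge2$.

Let $x\in\mathcal W(Q)$ be positive of norm one. Choose $d\ge2$ and a positive $y\in\mathcal W_d$ of norm one with $\|x-y\|<1/8$. The image of $y$ in $\mathcal O_{d+1}$ has norm one. By pure infiniteness there is $z\in\mathcal W_{d+1}$ with $\|z\|\le2$ and $z^*yz-1\in\mathcal K_{d+1}$.

If $s$ is one of the generating isometries of $\mathcal E_{d+1}$, then $s^{*m}ks^m\to0$ in norm for every compact $k$. Replacing $z$ by $zs^m$, we may assume that $\|z^*yz-1\|<1/2$. Then $\|z^*xz-1\|<1$, so $z^*xz$ is invertible. Thus $\mathcal W(Q)$ is simple and purely infinite.

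As a unital inductive limit of Cuntz–Toeplitz algebras, $\mathcal W(Q)$ is separable and nuclear, satisfies the UCT, and has invariant $(\mathbb Z,1,0)$. By the Kirchberg–Phillips theorem [Ph, Theorem 4.2.4], this invariant classifies unital separable nuclear simple purely infinite algebras satisfying the UCT. Hence $\mathcal W(Q)\cong\mathcal O_\infty$.

(c) Let $i,j$ lie in different blocks, and put $z=a_ja_i-q_{ij}a_ia_j$. From (2) and $|q_{ij}|=1$ we get
$$a_i^*z=q_{ii}q_{ij}\,za_i^*,\qquad a_j^*z=q_{jj}q_{ji}\,za_j^*.$$
Hence $z^*z=q_{ii}q_{jj}\,zz^*$. Taking norms gives $z=0$.

Fix a block $I$, and let $A$ be the universal algebra of the generators outside $I$. For $j\in I$, define an automorphism of $A$ by $\alpha_j(a_i)=\overline{q_{ij}}\,a_i$. These automorphisms commute. By the preceding paragraph, the relations between $I$ and its complement are equivalent to
$$ba_j=a_j\alpha_j(b)\qquad(b\in A,\ j\in I).$$

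Let $X=\bigoplus_{j\in I}e_jA$, with left action $be_j=e_j\alpha_j(b)$. Define $T(e_j\otimes e_i)=q_{ij}\,e_i\otimes e_j$ for $i,j\in I$. This is a bimodule map because the $\alpha_j$ commute. It is self-adjoint and braided, and $\|T\|<1$.

Comparing representations gives $\mathcal W(Q)=\mathcal W(X,T)$. By Theorem 7 this algebra is isomorphic to $\mathcal W(X,0)$, which is the algebra obtained by replacing the $I\times I$ entries of $Q$ by $0$. Repeating this for each block proves (c). ∎

## References

[BMNS] S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims, *Automorphic equivalence within gapped phases of quantum lattice systems*, Comm. Math. Phys. 309 (2012).

[Bo] M. Bożejko, *Completely positive maps on Coxeter groups and the ultracontractivity of the q-Ornstein–Uhlenbeck semigroup*, Banach Center Publ. 43 (1998).

[BS] M. Bożejko, R. Speicher, *Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces*, Math. Ann. 300 (1994).

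[BO] N. Brown, N. Ozawa, *C\*-algebras and finite-dimensional approximations*, Amer. Math. Soc., 2008.

[Cu1] J. Cuntz, *Simple C\*-algebras generated by isometries*, Comm. Math. Phys. 57 (1977).

[Cu2] J. Cuntz, *K-theory for certain C\*-algebras*, Ann. of Math. 113 (1981).

[DN] K. Dykema, A. Nica, *On the Fock representation of the q-commutation relations*, J. Reine Angew. Math. 440 (1993).

[HW] M. Hastings, X.-G. Wen, *Quasiadiabatic continuation of quantum states*, Phys. Rev. B 72 (2005).

[JPS] P. Jørgensen, D. Proskurin, Yu. Samoĭlenko, *On C\*-algebras generated by pairs of q-commuting isometries*, arXiv:math/0311115.

[JSW1] P. Jørgensen, L. Schmitt, R. Werner, *q-canonical commutation relations and stability of the Cuntz algebra*, Pacific J. Math. 165 (1994).

[JSW2] P. Jørgensen, L. Schmitt, R. Werner, *Positive representations of general commutation relations allowing Wick ordering*, J. Funct. Anal. 134 (1995).

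[Ka] E. Kakariadis, *Finite dimensional approximations for Nica–Pimsner algebras*, Ergodic Theory Dynam. Systems 40 (2020).

[KaP] E. Kakariadis, I. A. Paraskevas, *Finite-dimensional approximations for C\*-algebras of product systems*, arXiv:2610.08193.

[Kat] T. Katsura, *On C\*-algebras associated with C\*-correspondences*, J. Funct. Anal. 217 (2004).

[KN] M. Kennedy, A. Nica, *Exactness of the Fock space representation of the q-commutation relations*, arXiv:1009.0508.

[Ku] A. Kuzmin, *CCR and CAR algebras are connected via a path of Cuntz–Toeplitz algebras*, Comm. Math. Phys. 399 (2023); arXiv:2203.10058.

[KOPWY] A. Kuzmin, V. Ostrovskyi, D. Proskurin, M. Weber, R. Yakymiv, *On q-tensor products of Cuntz algebras*, arXiv:2112.06690.

[KuP] A. Kuzmin, N. Pochekai, *Faithfulness of the Fock representation of C\*-algebra generated by $q_{ij}$-commuting isometries*, arXiv:1704.02649.

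[La] P. Lax, *Symmetrizable linear transformations*, Comm. Pure Appl. Math. 7 (1954).

[LR] E. Lieb, D. Robinson, *The finite group velocity of quantum spin systems*, Comm. Math. Phys. 28 (1972).

[Ph] N. C. Phillips, *A classification theorem for nuclear purely infinite simple C\*-algebras*, Doc. Math. 5 (2000).

[Z] D. Zagier, *Realizability of a model in infinite statistics*, Comm. Math. Phys. 147 (1992).
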